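\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\on}{\operatorname}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Den}{\on{Den}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\on{tr}}

\begin{document}

\title{A higher Siegel--Weil formula for orthogonal groups}
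\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a higher Siegel--Weil formula for the everywhere unramified orthogonal groups $\SO(m)$ over function fields of odd characteristic. It equates the degrees of special $0$-cycles on orthogonal shtukas with $r$ legs with the $r$-th central derivatives of the non-singular Fourier coefficients of a Siegel Eisenstein series. We also prove an off-centre formula for special cycles of dimension $r$. The main step realizes Siegel series of quadratic forms by intersection cohomology sheaves. It uses the Fourier transform of nilpotent orbital complexes for the symmetric pair $(\SL(N),\SO(N))$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the arithmetic Siegel--Weil formula over function fields. Over number fields, this formula relates intersection numbers of special cycles to the first derivative of a Siegel Eisenstein series. For orthogonal groups it goes back to Gross--Keating \cite{GK} and Kudla \cite{Ku}, and its local form in arbitrary rank is due to Li--Zhang \cite{LZ}. Over function fields, Feng, Yun and Zhang \cite{FYZ1} found a formula for derivatives of every order. Their theorem treats non-singular Fourier coefficients for the unitary groups of an \'etale double cover. Feng, Howard and Mkrtchyan \cite{FHM} extended it to corank one. To our knowledge the orthogonal case has remained open. The closest result we know is the formula of Howard--Shnidman \cite{HS} for two unramified Heegner--Drinfeld cycles for $\mathrm{PGL}(2)=\SO(3)$.

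We treat $\SO(m)$ for all $m$. Let $\cE$ be a vector bundle of rank $n$ on a curve over $\mathbb F_q$, with a generically non-degenerate quadratic form $a$. It defines a special cycle $Z^r_\cE(a)$ over the stack of $\SO(m)$-shtukas with $r$ legs. It also defines a normalized Fourier coefficient $\widetilde E_a(\cE,s)$ of an Eisenstein series on $\mathrm{Mp}(2n)$. For $n=m-1$ our main result, Theorem~\ref{main}, reads
\[
\deg\,[Z^r_\cE(a)]=\Big(\frac{2}{\log q}\Big)^r\frac{d^r}{ds^r}\Big|_{s=0}\widetilde E_a(\cE,s).
\]
For $n=m-2$ it gives a similar formula for the degree of $Z^r_\cE(a)$ against tautological classes, provided the discriminant double cover is geometrically irreducible. This second formula is a higher analogue of the formula for Faltings heights in \cite{KRY}.

The unitary proof rests on Springer theory for Hermitian torsion sheaves, which is locally the classical theory. Torsion sheaves with a quadratic form are instead modelled on the split symmetric pair $(\SL(N),\SO(N))$. Chen, Vilonen and Xue \cite{CVX} showed that its Springer theory is governed by Hecke algebras at $-1$. They describe the Fourier transforms of the sheaves on the nilpotent cone, and use a counting argument to find those with full support.

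We apply this idea to Siegel series. We regard the Siegel series of the pencil $z-x$ as a function of the symmetric matrix $x$, and show that its Fourier transform is supported on matrices of square zero (Proposition~\ref{support}). The relevant orbital complexes have Fourier transforms of full support (Proposition~\ref{fano}). Hence Siegel series are determined by their values on forms with square-free discriminant (Theorem~\ref{geom}). The classical mass formula and purity then give the same property for the intersection numbers, and the square-free case is a direct computation.

The use of a Hitchin-type fibration and the Lefschetz formula follows \cite{YZ,FYZ1}, and the virtual classes follow \cite{FYZ2}. Over $\mathbb C$, the full support statement behind Proposition~\ref{fano} is contained in \cite{CVX,CVX1,CVX2}. We adapt their arguments to odd characteristic.

Section~\ref{sec-pre} collects facts on trace functions, Siegel series and Eisenstein series. Section~\ref{sec-FT} computes the Fourier transform. Section~\ref{sec-curve} transfers the result to an arbitrary curve. Section~\ref{sec-main} defines the special cycles and proves Theorem~\ref{main}.

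\section{Preliminaries}\label{sec-pre}

Let $k=\mathbb F_q$ with $q$ odd, and let $k_e$ be its extension of degree $e$. Sheaves have coefficients in $\Ql$, with $\ell\nmid q$, and functors are derived. We normalize $\IC(\cL)$ so that it is generically $\cL$ in degree $0$. We fix integers $n\ge1$ and
\[
m=n+\kappa,\qquad \kappa\in\{1,2\}.
\]

\subsection{Functions of full support}
Let $S$ be a $k$-scheme of finite type. A complex $\cK$ on $S$ has a trace function $[\cK]$ on $\bigsqcup_eS(k_e)$. Let $\cC(S)$ be the $\Ql$-span of these functions. By Chebotarev's theorem the simple perverse sheaves give a basis of $\cC(S)$, so we may identify classes in $K_0(S)$ with their trace functions. For smooth $S$, let $\cI(S)\subset\cC(S)$ be the span of the simple perverse sheaves of \emph{full support}, that is, whose support is a component of $S$.

\begin{lemma}\label{full}
Let $S$ be smooth.
\begin{enumerate}
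\item An element of $\cI(S)$ that vanishes on a dense open subset is zero.
\item The spaces $\cI$ are stable under smooth pull-back and under multiplication by trace functions of lisse sheaves.
\item Let $u_i:S_i\to S$ be smooth, jointly surjective maps whose non-empty geometric fibres are irreducible. If $\varphi\in\cC(S)$ and $u_i^*\varphi\in\cI(S_i)$ for all $i$, then $\varphi\in\cI(S)$.
\item Let $\cK$ be a pure complex with $[\cK]\in\cI(S)$, and let $H\in\on{End}\cK$. Then the function $p\mapsto\tr(H\circ\Fr_p,\cK_{\bar p})$ lies in $\cI(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from linear independence. The operations in (2) commute with $\IC$. They preserve semisimplicity of local systems, once the lisse sheaf is replaced by its semisimplification. In (3), shifted pull-back from the open image of $u_i$ is fully faithful and preserves simple objects \cite[4.2.5--4.2.6]{BBD}, so no constituents cancel.

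In (4), the sheaves ${}^pH^i\cK$ are pure of distinct weights. Their constituents therefore cannot cancel in $[\cK]$, and all have full support. Now decompose each ${}^pH^i\cK$ into generalized eigenspaces of $H$.
\end{proof}

\subsection{Siegel series}
Let $F=k((\varpi))$ and $O=k[[\varpi]]$, and let $\chi$ be the quadratic character of $O^\times$. Let $V$ be a self-dual quadratic $O$-lattice of rank $m$ and determinant $\delta$. Let $V_i$ be its orthogonal sum with $i$ hyperbolic planes. Put $\epsilon(V)=0$ if $m$ is odd. If $m$ is even, put $\epsilon(V)=1$ for split $V$ and $\epsilon(V)=-1$ otherwise. Set
\[
N_V(T)=(1-\epsilon(V)q^{-m/2}T)\prod_{0<2j<m}(1-q^{-2j}T^2).
\]
Then $N_V(q^{-i})=\on{vol}\SO(V_i)/\on{vol}\SO(2i+1)$, where $\on{vol}G=|G(k)|q^{-\dim G}$.

Let $\Lambda$ be a non-degenerate integral lattice of rank $n$. Its representation density is
\[
\alpha(V,\Lambda)=\lim_{b\to\infty}q^{-b(mn-n(n+1)/2)}\,\#\{\text{form-preserving maps }\Lambda/\varpi^b\to V/\varpi^b\}.
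\]
The normalized Siegel series is the rational function with
\[
\Den(\Lambda,q^{-i})=\alpha(V_i,\Lambda)/N_V(q^{-i})\qquad(i\ge0).
\]

Write an integral lattice of rank $n$ as $\Lambda'=\Lambda'_0\perp\Lambda'_1$, where $\Lambda_0'$ is self-dual and the form on $\Lambda'_1$ is divisible by $\varpi$. Let $\tau$ be the rank of $\Lambda'_1$. Let $U$ be the orthogonal complement of $\Lambda'_0$ in $V$, and let $\eta=\epsilon(U)$. Thus $\eta=0$ if $\tau+\kappa$ is odd, and $\eta=\chi((-1)^{(\tau+\kappa)/2}\delta\det\Lambda'_0)$ otherwise. Put
\[
\mathfrak m(\Lambda',T)=
\begin{cases}
(1-\eta q^{-1}T)^{-1}&\text{if }(\kappa,\tau)=(2,0),\\
(1+\eta q^{(\tau-\kappa)/2}T)\prod_{0\le 2j<\tau-\kappa}(1-q^{2j}T^2)&\text{otherwise.}
\end{cases}
\]
The formula of Cho--Yamauchi \cite{CY} (see also \cite[\S3]{LZ}) is
\begin{equation}\label{CY}
\Den(\Lambda,T)=\sum_{\Lambda\subset\Lambda'\subset\Lambda'^\vee}(q^{1-\kappa}T^2)^{\on{length}(\Lambda'/\Lambda)}\,\mathfrak m(\Lambda',T).
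\end{equation}
To obtain it in this normalization, sort the embeddings of $\Lambda$ by the saturation $\Lambda'$ of the image, and count primitive embeddings modulo $\varpi$. Then $\mathfrak m(\Lambda',q^{-i})$ is the density of isotropic $\tau$-frames in $U_i/\varpi$, divided by $N_U(q^{-i})$.

The lattices $\Lambda'$ correspond to the isotropic submodules of the discriminant module $\Lambda^\vee/\Lambda$. Since $q$ is odd, the discriminant module of $\Lambda'$ determines $\Lambda_1'$. Hence, for fixed $\kappa$,
\begin{equation}\label{depends}
\begin{gathered}
\Den(\Lambda,T)\text{ depends only on }\Lambda^\vee/\Lambda\text{ with its }F/O\text{-valued form}\\
\text{and on the class of }\delta\det\Lambda\text{ in }F^\times/F^{\times2}.
\end{gathered}
\end{equation}

We also use the classical expression by Gauss sums. Let $a$ be a Gram matrix of $\Lambda$ and $\psi_F$ a character of $F$ of conductor $O$. For even $m$, as power series in $T$,
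\begin{equation}\label{gauss}
N_V(T)\Den(\Lambda,T)=\sum_{\beta\in\on{Sym}_n(F/O)}\psi_F(\tr a\beta)\,\big(\epsilon(V)q^{-m/2}T\big)^{\nu(\beta)},
\end{equation}
where $\nu(\beta)$ is the length of $(O^n+\beta O^n)/O^n$. This is Fourier inversion: after diagonalizing $\beta$, the Gauss integral over $V_i^n$ is $(\epsilon(V)q^{-m/2-i})^{\nu(\beta)}$.

\subsection{Quadratic bundles}
Let $X$ be a smooth projective geometrically connected curve over $k$, of genus $g$ and with function field $K$. Fix a line bundle $\delta$ with an isomorphism $\delta^2\cong\cO_X$.

Let $\cE$ be a bundle of rank $n$ and let $a:\cE\to\cE^\vee$ be symmetric and injective. We write $Q=\on{coker}a$ for the discriminant module and $D=\on{div}(\det a)$. The degree of $D$ is $d=-2\deg\cE$. Define
\[
\cD(a,T)=\prod_{v\in|X|}\Den(\cE_v,T^{\deg v}),
\]
where the factor at $v$ is formed over the completed local ring, with determinant $\delta_v$.

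View $-\det a$ as a section of $(\delta\otimes\det\cE)^{-2}$. Its square root defines a double cover $Y_a\to X$ and a quadratic local system $\chi_a$ on $X-D$. \emph{When $\kappa=2$ we always assume that $Y_a$ is geometrically irreducible.} This holds, for example, if $D$ has a point of odd multiplicity. By \eqref{CY}, $\cD(a,T)$ is then a polynomial whose degree is bounded in terms of $g$ and $d$. Put
\[
h=d/2\quad(\kappa=1),\qquad h=g-1+d/2\quad(\kappa=2).
\]
If $D$ is reduced, \eqref{CY} gives
\begin{equation}\label{generic}
\cD(a,T)=
\begin{cases}
\prod_{v\in D}(1+\eta_vT^{\deg v})&(\kappa=1),\\
\det(1-q^{-1}T\,\Fr\mid H^1(Y_{a,\bar k})^-)&(\kappa=2).
\end{cases}
\end{equation}
Here the minus sign denotes the anti-invariant part. Both polynomials have degree $2h$.

Choose a $k$-scheme $B$ of finite type, smooth over the stack of bundles of rank $n$ and degree $-d/2$. Any given $\cE$ comes from a $k$-point of such a $B$, for example of an open subset of a Quot scheme. Let $A$ be the scheme of pairs consisting of a point of $B$ and a form $a$ as above. Let $A^\circ\subset A$ be the open locus where $D$ is reduced.

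The coefficients of $\cD$ are classes in $K_0(A)$. Indeed, the sum in \eqref{CY} runs over the projective $A$-scheme of isotropic subsheaves of $Q$. On the product of this scheme with $X$, the loci where $\tau$ is constant are locally closed, and on each of them $\eta$ is zero or the trace of a quadratic local system. Using $1+y=(1-y^2)/(1-y)$, we can thus write $\prod_v\mathfrak m$ as a ratio of fibrewise $L$-functions of constructible sheaves.

\subsection{Eisenstein series}
Let $E(\,\cdot\,,s)$ be the Siegel Eisenstein series on $\mathrm{Mp}_{2n}(\mathbb A_K)$ attached by the Weil representation to the self-dual lattices of rank $m$ and determinant $\delta$. We place the Siegel--Weil point at $s=0$. This is the centre of symmetry if $\kappa=1$, and lies at distance $1/2$ from it if $\kappa=2$.

Represent $\cE$ by an element of the Siegel Levi subgroup. The $a$-th Fourier coefficient at that element is a product of local Whittaker integrals. At $s=i\in\mathbb N$ these are the densities $\alpha(V_i,\cE_v)$, up to elementary factors (cf.\ \cite[Appendix]{Ku}). Translation by the Levi element contributes $q^{ds/2}$. So the coefficient is $c(s)\,c'\,\widetilde E_a(\cE,s)$, where
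\begin{equation}\label{eis}
\widetilde E_a(\cE,s)=q^{hs}\,\cD(a,q^{-s}).
\end{equation}
Here $c'\neq0$ is independent of $a$ and $s$. The factor $c(s)$ is an exponential times $\prod_vN_{V_v}(q^{-s\deg v})$, and is independent of $\cE$ and $a$. As in \cite{FYZ1}, we remove these factors and take \eqref{eis} as the normalized Fourier coefficient.

\section{Fourier transform of Siegel series for $(\SL(N),\SO(N))$}\label{sec-FT}

Let $N\ge3$ with $N\equiv\kappa\pmod 2$. Let $W=k^N$ be a split quadratic space with Gram matrix $J$, and let $\Lg_1$ be the space of symmetric $N\times N$ matrices. We view $x\in\Lg_1$ as a second form on $W$, or as the self-adjoint operator $J^{-1}x$, with characteristic polynomial $f_x$. We impose no trace condition. The dual space is $\on{Sym}^2W$, with pairing $\tr(x\xi)$. Let
\[
\cO_i=\{\xi\in\on{Sym}^2W\mid \xi J\xi=0,\ \on{rank}\xi=i\}.
\]
These are the nilpotent elements of Jordan type $2^i1^{N-2i}$.

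Consider the $k[z]$-lattice with Gram matrix $zJ-x$. Its discriminant module is $W$, with $z$ acting by $J^{-1}x$. Let $\cD_W(x,T)$ be the product of its Siegel series over all closed points of $\mathbb A^1$, formed with self-dual lattices of rank $N+\kappa$ and determinant $\det J$. The square class in \eqref{depends} is then that of $f_x$. As before, the coefficients of $\cD_W$ are classes in $K_0(\Lg_1)$.

\begin{proposition}\label{support}
The Fourier transform of each coefficient of $\cD_W$ has the form $\sum_ic_i\mathbf 1_{\cO_i}$, with $c_i\in\cC(\on{Spec}k)$.
\end{proposition}

Let $\Lg_1'\subset\Lg_1$ be the open subset where $f_x$ is not a square over $\bar k$. Let $F_i(x)$ be the variety of $i$-dimensional subspaces of $W$ that are isotropic for both $J$ and $x$.

\begin{proposition}\label{fano}
The functions $x\mapsto\#F_i(x)$ lie in $\cI(\Lg_1')$.
\end{proposition}

\begin{corollary}\label{model}
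The coefficients of $\cD_W$ lie in $\cI(\Lg_1')$.
\end{corollary}

\begin{proof}
Consider the proper maps
\[
\sigma_i:\{(I,\xi)\mid I\in\on{OGr}(i,W),\ \xi\in\on{Sym}^2I\}\to\overline{\cO}_i.
\]
The fibre over a point of $\cO_j$ is a split Grassmannian $\on{OGr}(i-j,N-2j)$. So the functions $[\sigma_{i*}\Ql]$ are related to the $\mathbf 1_{\cO_j}$ by a unitriangular matrix over $\cC(\on{Spec}k)$. The Fourier transform of $[\sigma_{i*}\Ql]$ is $q^{i(i+1)/2}\#F_i(x)$. Now apply the two propositions.
\end{proof}

\subsection{Proof of Proposition~\ref{support}}
We work over $k$; the same computation applies over every $k_e$. Fix a non-trivial character $\psi$ of $k$, and use the residue characters defined by $dz$ in \eqref{gauss}. A collection of polar parts on $\mathbb A^1$ is the same as a symmetric matrix of rational functions
\[
\beta=\beta_1z^{-1}+\beta_2z^{-2}+\cdots
\]
vanishing at $\infty$. The sum of the residues of $\tr((zJ-x)\beta)\,dz$ on $\mathbb A^1$ is $\tr(J\beta_2)-\tr(x\beta_1)$. Up to an invertible power series independent of $x$, the series $\cD_W(x,T)$ is therefore
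\[
\sum_\xi\psi(-\tr x\xi)\,\Phi(\xi),\qquad
\Phi(\xi)=\sum_{\beta:\ \beta_1=\xi}\psi(\tr J\beta_2)\,Y^{\nu(\beta)}.
\]
Here $Y=\pm q^{-(N+\kappa)/2}T$ and $\nu(\beta)=\sum_v\nu_v(\beta)\deg v$.

For any matrix $\beta$ of rational functions, define $\nu(\beta)$ by the same sum over all points of $\mathbb P^1$. It is the degree of the map $\mathbb P^1\to\on{Gr}(N,2N)$ given by the graph of $\beta$. In particular it does not change when a constant linear automorphism is applied to the graph.

Fix $\xi$ of rank $i$. Choose a basis of $W$ in which $\xi=\on{diag}(\xi_0,0)$, with $\xi_0$ invertible. In block form, the condition $\beta_1=\xi$ reads
\[
\beta=\begin{pmatrix}P&R\\R^t&S\end{pmatrix},\qquad P=\xi_0z^{-1}+O(z^{-2}),\qquad R,S=O(z^{-2}).
\]
Exchange, with a sign, the first $i$ coordinates of the source and of the target. This turns the graph of $\beta$ into the graph of
\[
\begin{pmatrix}-P^{-1}&P^{-1}R\\R^tP^{-1}&S-R^tP^{-1}R\end{pmatrix}
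=\begin{pmatrix}-z\xi_0^{-1}+c&0\\0&0\end{pmatrix}+\beta',
\qquad \beta'=\begin{pmatrix}P'&R'\\R'^t&S'\end{pmatrix},
\]
where $c$ is constant and $\beta'$ vanishes at $\infty$. The map $\beta\mapsto(c,\beta')$ is a bijection onto the pairs of symmetric matrices of this kind with $S'=O(z^{-2})$. The pole at $\infty$ has length $i$, so $\nu(\beta)=\nu(\beta')+i$. Expanding at $\infty$ gives
\[
P_2=\xi_0c\,\xi_0,\qquad R_2=\xi_0R_1',\qquad S_2=S_2'.
\]
Writing $J$ in blocks, we obtain
\[
\tr J\beta_2=\tr(J_{11}\xi_0c\,\xi_0)+2\tr(J_{21}\xi_0R'_1)+\tr(J_{22}S'_2).
\]

The sum over $c$ vanishes unless $J_{11}=0$, that is, unless $\xi\in\cO_i$. In that case substitute $\gamma\beta'\gamma^t$ for $\beta'$, where $\gamma=\on{diag}(\xi_0^{-1},1)$. This preserves $\nu(\beta')$ and removes $\xi_0$ from the sum. So $\Phi(\xi)$ depends only on the image of $\xi$, and by Witt's theorem only on $i$. Finally, the Fourier transform preserves $\cC$ and $\cO_i(k)\neq\emptyset$, so the values lie in $\cC(\on{Spec}k)$.\qed

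\subsection{Proof of Proposition~\ref{fano}}
If $i=N/2$, a point of $F_i(x)$ is a Lagrangian stable under $J^{-1}x$. Its existence forces $f_x$ to be a square, so $F_i(x)=\emptyset$ on $\Lg_1'$.

Let $i\le i_0=\lfloor(N-1)/2\rfloor$, and work over $\bar k$. Over the orbit $\cO_j$, the map $\sigma_i$ is pulled back from a smooth proper fibration over the simply connected variety $\on{OGr}(j,W)$. So $\sigma_{i*}\Ql$ has constant cohomology sheaves on each $\cO_j$. By the decomposition theorem it is a sum of shifts of the $\IC(\cO_j,\Ql)$, $j\le i$.

Let $\check\sigma_i$ be the family with fibres $F_i(x)$. Applying the Fourier transform $\mathfrak F$, we see that $\check\sigma_{i*}\Ql$ is a sum of shifts of simple objects from the list
\[
\mathfrak F\,\IC(\cO_j,\Ql),\qquad 0\le j\le i_0.
\]
The list has $i_0+1$ members. All of them have full support if the generic cohomology of $F_{i_0}(x)$ contains $i_0+1$ non-isomorphic irreducible local systems. To check this we use the description of maximal linear spaces in a smooth intersection of two quadrics, valid in odd characteristic \cite{Re,Wa}.

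If $N$ is odd, $F_{i_0}(x)$ is a torsor under the stabilizer $\{\pm1\}^N/\pm1$ of $x$ in $\SO(W)$. The characters of this group are indexed by the even subsets of $\{1,\dots,N\}$. Grouping them by the size of the subset gives $i_0+1$ non-zero local subsystems. These have no common constituent, because $\SO(W)$ is connected and so morphisms between them are equivariant.

If $N$ is even, $F_{i_0}(x)$ is a torsor under the Jacobian of the hyperelliptic curve of genus $i_0$ branched at the roots of $f_x$. Over the space of square-free polynomials, the monodromy of its $H^1$ is Zariski dense in $\mathrm{Sp}(2i_0)$ \cite[Ch.~10]{KS}. The map $x\mapsto f_x$ is smooth with connected fibres over this space, so the monodromy is unchanged by pull-back. Thus $\wedge^*H^1$ has $i_0+1$ non-isomorphic constituents.\qed

\section{Siegel series on a curve}\label{sec-curve}

\begin{theorem}\label{geom}
The scheme $A$ is smooth, $A^\circ$ is dense in it, and the coefficients of $\cD(a,T)$ lie in $\cI(A)$.
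\end{theorem}

In other words, the coefficients of the Siegel series are the trace functions of the $\IC$ extensions of the local systems in \eqref{generic}. For $n=1$ and $\kappa=2$, compare the Macdonald formula of \cite{MY,MS}.

We prove the theorem by comparing $A$ with $\Lg_1'$. Fix $N\ge2d+3$ with $N\equiv\kappa\pmod2$. Fix also a closed point $o\in X$ and a large integer $b$. Let $S$ be the scheme classifying the following data:
\begin{itemize}
\item a point $a\in A$ whose divisor $D$ avoids $o$;
\item a function $z\in H^0(X,\cO(bo))$ that is \'etale along $D$ and embeds $D$ in $\mathbb A^1$;
\item an element $x\in\Lg_1$ and an isometric $z$-linear embedding $z_*Q\to(W,x)$, such that $f_x=f_1f_2$, where $f_1$ is the equation of $z(D)$ and $f_2$ is square-free and prime to $f_1$;
\item a generator $\theta$ of $(\delta\otimes\det\cE)|_D$ with $(\det a)(\theta^2)=z^*f_x$ in $\cO(-D)|_D$.
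\end{itemize}
Here the residue identifies torsion $k[z]$-modules carrying a perfect symmetric $k(z)/k[z]$-valued form with quadratic spaces carrying a self-adjoint operator. We write $\mathcal Q_d$ for the stack of such objects of length $d$, so that $\mathcal Q_N=[\Lg_1/\mathrm O(W)]$.

\begin{proposition}\label{chart}
The projections $S\to\Lg_1'$ and $S\to A$ are smooth. The geometric fibres of the second are irreducible and non-empty wherever $D$ avoids $o$.
\end{proposition}

\subsection{Proof of Proposition~\ref{chart}}
We first show that $(a,z)\mapsto z_*Q\in\mathcal Q_d$ is smooth. The function $z$ identifies the formal neighbourhoods of $D$ and $z(D)$. So it suffices to lift $(\cE,a)$ along a small extension of Artin rings, given a lift $Q'$ of $Q$.

On the formal neighbourhood of $D$, lift $\cE^\vee\to Q$ to a surjection $\mathcal G\to Q'$ from a free module. Its kernel $\cE'$ is a free lift of $\cE$. Choose a meromorphic symmetric form on $\mathcal G$ that lifts $a^{-1}$ and whose polar part is the form pulled back from $Q'$. It maps $\cE'$ to $\mathcal G^\vee$, isomorphically by Nakayama's lemma. This gives the required lift near $D$. On the complement of $D$, made affine by removing a further point, $(\cE,a)$ is an $\mathrm O(n)$-torsor. This torsor and the gluing data lift because $\mathrm O(n)$ is smooth.

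The direct sum map $\mathcal Q_d\times\mathcal Q_{N-d}\to\mathcal Q_N$ is \'etale where the supports are disjoint, and the choice of $\theta$ is \'etale. Hence both projections are smooth. Since $f_x$ has a simple root, $x$ lies in $\Lg_1'$.

Now fix a geometric point $a$. The functions $z$ form a non-empty open subset of a vector space. For each $z$, the isometric embeddings of the underlying quadratic space form the irreducible variety $\mathrm O(N)/\mathrm O(N-d)$. As $N-d\ge d$, the pairs $(\theta,f_2)$ form a non-empty open subset of an affine space bundle over the irreducible variety of generators $\theta$. Finally, the self-adjoint operators on the complement with characteristic polynomial $f_2$ form one $\SO(N-d)$-orbit.\qed

\subsection{Proof of Theorem~\ref{geom}}
The first two assertions follow from Proposition~\ref{chart} by varying $o$. By Lemma~\ref{full}(3), it remains to prove the third after pull-back to $S$. By Corollary~\ref{model}, the coefficients of $\cD_W(x,T)$ lie in $\cI(S)$. By \eqref{depends} and the existence of $\theta$, the factors of $\cD(a,T)$ at $D$ equal those of $\cD_W(x,T)$ at $z(D)$.

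Suppose that $\kappa=1$. Then
\[
\cD(a,T)=\cD_W(x,T)\prod_{w\mid f_2}(1+\eta_wT^{\deg w})^{-1}.
\]
The scheme $\{f_2=0\}$ is finite \'etale over $S$, so the coefficients of the last product are classes of lisse sheaves. We conclude by Lemma~\ref{full}(2).

Suppose that $\kappa=2$. The two series now contain different global $L$-functions, and we use the Kazhdan--Lusztig characterization of $\IC$ classes. Put $\mathbb D=\mathcal Hom(-,\Ql)$. Say that $\varphi\in K_0(S)$ has property $(*_j)$ if
\begin{enumerate}
\item[(a)] $\mathbb D\varphi=\varphi(j)$, and
\item[(b)] every irreducible closed $Z\subset S$ of codimension $c>0$ has a dense open subset on which the stalks of $\varphi$ have weights $<j+c$.
\end{enumerate}
If $\cL$ is pure of weight $j$ and $\cL^\vee\cong\cL(j)$, then $[\IC(\cL)]$ has $(*_j)$, by the purity of $\IC$ \cite[5.3.2]{BBD} and the support condition.

A class with $(*_j)$ that vanishes generically is zero. Otherwise, on a smooth open subset of a component of its support, of codimension $c>0$, it is a non-zero virtual local system $\cL$ with $\cL^\vee(-c)=\cL(j)$. The weights of $\cL$ are then symmetric about $j+c$, which contradicts (b).

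Write $\cD(a,qT)=\sum_jP_jT^j$. Generically $P_j=(-1)^j[\wedge^jH^1(Y_a)^-]$. It thus suffices to prove that $P_j$ has $(*_j)$.

Let $\chi_x$ be the quadratic local system defined by $-f_x$. It is unramified at $\infty$ because $N$ is even. Let $\sum_jP_j'T^j$ be $\cD_W(x,qT)$ multiplied by the Euler factor of $\chi_x$ at $\infty$, which is independent of $x$. Then $P'_j$ lies in $\cI(S)$, and generically it is $(-1)^j\wedge^jH^1$ of a smooth hyperelliptic curve. Hence $P'_j$ has $(*_j)$. Moreover
\[
P_j=\sum_i\rho_iP'_{j-i},\qquad\text{where}\quad\sum_i\rho_iT^i=\det(1-T\,\Fr\mid C)
\]
and $C\in K_0(S)$ is the fibrewise difference
\[
C=[R\Gamma_c(\mathbb P^1-\{f_x=0\},\chi_x)]-[R\Gamma_c(X-D,\chi_a)].
\]
We need two facts about $C$ at a closed point $p\in S$.

First, the boundary contributions at $D$ and $z(D)$ cancel, and there are none at the roots of $f_2$. Both characters are geometrically non-trivial. So $C_p$ is the difference of the groups $H^1$ of their middle extensions. It follows that $\rho_{i,p}$ is pure of weight $i$ and that $\rho_{i,p}^\vee=\rho_{i,p}(i)$.

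Second, the restriction of $C$ to the henselization $S_p^h$ is the constant class $C_p$. Extend $\chi_a$ and $\chi_x$ by zero to $X\times S$ and $\mathbb P^1\times S$. They are universally locally acyclic over $S$ outside $D$ and $z(D)$, which are finite over $S$. In this situation Deligne's theorem on vanishing cycles over a general base applies (see \cite{Or}). For each point $p'\in S_p^h$, it identifies the cone of the specialization map from the cohomology at $\bar p$ to that at $\bar p'$ with a sum of local terms over $D_{\bar p}$. The identification is Galois equivariant, and each term depends only on the sheaf on the strict henselization at that point. The function $z$ and the Hensel lift of $\theta$ identify the local terms of the two families. Hence $C_{p'}=C_p$ as virtual Galois representations for all $p'$, which proves the claim.

The first fact gives (b) for $P_j$. For (a), note that $(\mathbb D\varphi)_p$ depends only on the class of $\varphi$ on $S_p^h$. By the second fact $\rho_i$ is constant there. Therefore
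\[
(\mathbb DP_j)_p=\sum_i\rho_{i,p}^\vee\,(\mathbb DP'_{j-i})_p=P_{j,p}(j)
\]
at every closed point $p$. This proves (a).\qed

\section{Special cycles on orthogonal shtukas}\label{sec-main}

An \emph{orthogonal bundle} is a self-dual quadratic bundle $\cV$ of rank $m$ on $X$ with an isometry $\det\cV\cong\delta$. An isotropic line $L\subset\cV_y$ at a point $y\in X$ defines an elementary modification $\cV\dashrightarrow\cV'$. Namely, $\cV'$ is the other self-dual lattice containing the inverse image of $L^\perp$ in $\cV$. The inverse modification is defined by a line $L'\cong L^{-1}\otimes\omega_{X,y}$. In families we put
\[
\lambda=\tfrac12c_1(L'\otimes L^{-1})=\tfrac12c_1(\omega_X)-c_1(L).
\]

An \emph{orthogonal shtuka with $r$ legs} is a chain of elementary modifications $\cV_0\dashrightarrow\cdots\dashrightarrow\cV_r$ with an isomorphism $\cV_r\cong(\mathrm{id}_X\times\Fr)^*\cV_0$. The legs give classes $\lambda_1,\dots,\lambda_r$. The special cycle $Z^r_\cE(a)$ classifies shtukas together with maps $t_i:\cE\to\cV_i$ that pull the form back to $a$ and are compatible with the modifications and with Frobenius.

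To define its virtual class, let $M$ be the stack of triples $(a,\cV,t)$, where $a\in A$ and $t:\cE\to\cV$ pulls the form back to $a$. Let $\pi:M\to A$ be the projection.

\begin{lemma}\label{proper}
The stack $M$ is smooth and Deligne--Mumford. The map $\pi$ is proper, and it is smooth over $A^\circ$.
\end{lemma}

\begin{proof}
The map $\mathfrak{gl}(\cE)\oplus\mathfrak{so}(\cV)\to\mathcal Hom(\cE,\cV)$ is generically surjective. The obstructions to deforming $(\cE,\cV,t)$ lie in $H^1$ of its cokernel, which is zero. So $M$ is smooth.

Let $U=t(\cE)^\perp$. At a geometric point of $M$, the generic fibre of $U$ is anisotropic; for $\kappa=2$ this is our assumption on $Y_a$. A non-zero infinitesimal automorphism would have constant non-zero eigenvalues on $U$, hence an isotropic eigenline. So $M$ is Deligne--Mumford. A line subbundle of $\cV$ either maps non-trivially to $\cE^\vee$, or lies in $U$ and has degree $\le0$. So the bundles $\cV$ form a bounded family, and $\pi$ is of finite type.

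We check the valuative criterion over a discrete valuation ring $R$. At the generic point of the special fibre of $X_R$, the form $a$ is unimodular. Extending $(\cV,t)$ over this point thus amounts to choosing a self-dual lattice in $U$. After a ramified quadratic extension of $R$ such a lattice exists. It is unique because its reduction is anisotropic. The bundle, its form, the map $t$ and all isomorphisms then extend uniquely over the remaining closed points of the regular surface $X_R$.

Over $A^\circ$ the map $t$ is injective on every fibre. The relative deformation complex $\mathfrak{so}(\cV)\to\mathcal Hom(\cE,\cV)\to\on{Sym}^2\cE^\vee$ is then a resolution of $\wedge^2U$. Since $H^2(X,\wedge^2U)=0$, the map $\pi$ is smooth there.
\end{proof}

Let $\Hk$ classify points of $M$ together with $y\in X$ and an isotropic line $L\subset\cV_y$ orthogonal to $t(\cE_y)$. The last condition says that $t$ also maps into $\cV'$. So $\Hk$ is a self-correspondence of $M$ over $A$, with proper projections. It is the zero locus of a section of $\cE_y^\vee\otimes L^{-1}$ on a smooth quadric bundle over $M\times X$. Its localized Euler class $[\Hk]$ has dimension $\dim M+\kappa-1$.

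The stack $Z^r_\cE(a)$ is the part over $a\in A(k)$ of the intersection of $\Hk\times_M\cdots\times_M\Hk$ with the graph of Frobenius. In particular it is proper. Following \cite{FYZ2}, we set
\[
[Z^r_\cE(a)]=\big((\mathrm{id},\Fr_M)^![\Hk]^{*r}\big)_a,
\]
where $*$ is the refined composition of correspondences. This class has dimension $r(\kappa-1)$. It is the fundamental class of the derived structure obtained by imposing the conditions on the $t_i$ in $R\Gamma(X,\mathcal Hom(\cE,\cV_i))$, so it does not depend on $B$.

Our main result is the following.

\begin{theorem}\label{main}
Let $\cE$ be a vector bundle of rank $n$ on $X$, and let $a:\cE\to\cE^\vee$ be symmetric and injective.
\begin{enumerate}
\item If $n=m-1$, then for all $r\ge0$
\[
\deg\,[Z^r_\cE(a)]=\Big(\frac{2}{\log q}\Big)^r\frac{d^r}{ds^r}\Big|_{s=0}\widetilde E_a(\cE,s).
\]
\item If $n=m-2$ and $Y_a$ is geometrically irreducible, then for all even $r\ge0$
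\[
\deg\big(\lambda_1\cdots\lambda_r\cap[Z^r_\cE(a)]\big)=2q^h\Big(\frac{2}{\log q}\Big)^r\frac{d^r}{ds^r}\Big|_{s=0}\widetilde E_a(\cE,s).
\]
\end{enumerate}
\end{theorem}

In (2) there are no shtukas for odd $r$, since each modification changes the second Stiefel--Whitney class.

\subsection{Proof of Theorem~\ref{main}}
Put $\gamma=1$ if $\kappa=1$, and $\gamma=2q^h$ if $\kappa=2$. Write $\cD(a,T)=\sum_jc_j(a)T^j$. By \eqref{eis}, the right-hand side in both parts is $\gamma\sum_j(2h-2j)^rc_j(a)$.

Let $\cK=\pi_*\Ql$. It is pure by Lemma~\ref{proper}. The cycle $\lambda^{\kappa-1}\cap[\Hk]$ has dimension $\dim M$ and defines an endomorphism $H$ of $\cK$. We use the Lefschetz formula of \cite[Proposition~A.12]{YZ}. For a smooth Deligne--Mumford stack proper over $A$, it computes the intersection number over $a\in A(k)$ of such a cycle with the graph of Frobenius as a trace on the stalk at $a$. So the left-hand side in both parts is $\tr(H^r\Fr_a,\cK_{\bar a})$, and we must show that
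\begin{equation}\label{goal}
\tr(H^r\Fr_a,\cK_{\bar a})=\gamma\sum_j(2h-2j)^rc_j(a).
\end{equation}
We view both sides as functions on $\bigsqcup_eA(k_e)$, with $q^e$ in place of $q$ over $k_e$.

For $r=0$, \eqref{goal} is Siegel's mass formula in Weil's form \cite{We}:
\begin{equation}\label{mass}
\sum_{(\cV,t)}\frac1{|\on{Aut}(\cV,t)|}=\gamma\,\cD(a,1).
\end{equation}
We recall how the constant arises. If $a$ is not represented over $K$, both sides vanish by the Hasse principle. Otherwise Witt's theorem unfolds the sum into the Tamagawa number of $\SO(U)$, times a power of $q$, times $\prod_v\alpha(V_v,\cE_v)/\on{vol}\SO(V_v)$. The Tamagawa number is $\kappa$. The product, regularized by $L(1,\chi_a)$ when $\kappa=2$, is $\cD(a,1)$. The exponent of $q$ is
\[
\chi(X,\mathcal Hom(\cE,\cV))-\chi(X,\on{Sym}^2\cE^\vee)-\chi(X,\mathfrak{so}(\cV)),
\]
which by Riemann--Roch is $0$ for $\kappa=1$ and $h$ for $\kappa=2$.

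By \eqref{mass} and Theorem~\ref{geom}, we have $[\cK]\in\cI(A)$. Lemma~\ref{full}(4) now shows that the left side of \eqref{goal} lies in $\cI(A)$ for every $r$. The right side does so by Theorem~\ref{geom}. By Lemma~\ref{full}(1), the theorem is reduced to the next proposition.

\begin{proposition}\label{reduced}
Equation \eqref{goal} holds on $A^\circ$, for all $r$ if $\kappa=1$ and for even $r$ if $\kappa=2$.
\end{proposition}

\subsection{Proof of Proposition~\ref{reduced}}
Over $A^\circ$, the sheaf $U=t(\cE)^\perp$ is a subbundle of rank $\kappa$, and its form degenerates to first order along $D$. The stack $\Hk$ is the scheme of isotropic lines in $U$. Over a point $a$ it is therefore $D\times M_a$ if $\kappa=1$, and $Y_a\times M_a$ if $\kappa=2$. It is smooth of the expected dimension, so $[\Hk]$ is its fundamental class and $H$ can be computed on fibres. Extending $k$, we may assume that $a\in A^\circ(k)$.

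Suppose that $\kappa=1$. The isometry $\det\cV\cong\delta$ determines the generic fibre of $(\cV,t)$ up to unique isomorphism. So $M_{\bar a}$ is the set of self-dual lattices containing $\cE$ in a fixed quadratic space. There is one local choice away from $D$. At each $y\in D(\bar k)$ there are two, and the modification at $y$ exchanges them. Thus
\[
\cK_{\bar a}=\bigotimes_{y\in D(\bar k)}(\mathbf 1\oplus\on{sgn}_y),
\]
and $H$ is the sum of the $d$ exchanges. It acts by $d-2j=2h-2j$ on the terms with $j$ sign factors. At a closed point $v\in D$, the two choices correspond to the two isotropic lines of a binary space of sign $\eta_v$. So the trace of Frobenius on the terms with $j$ sign factors is the coefficient of $T^j$ in $\prod_v(1+\eta_vT^{\deg v})$. By \eqref{generic} this is $c_j(a)$, as required.

Suppose that $\kappa=2$. Write $Y=Y_a$, with involution $\iota$. By Witt's theorem any two pairs $(\cV,t)$ are \'etale locally isomorphic. Their sheaf of automorphisms is $\cO_Y^\times/\cO_X^\times$, acting on $U$ through $u\mapsto u/\iota(u)$. Near $D$ this is the description of the centralizer of a regular element for $\SO(3)=\mathrm{PGL}(2)$. The fibre $M_a$ is non-empty by \eqref{mass}, since $\cD(a,1)\ne0$ by \eqref{generic}. Hence it is a torsor under the Picard stack $\on{Pic}(Y)/\on{Pic}(X)$, and
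\begin{equation}\label{prym}
H^j(M_{\bar a})=H^0(M_{\bar a})\otimes\wedge^jH^1(Y_{\bar k})^-.
\end{equation}
The modification at $y\in Y$ is translation by $\cO_Y(y)$. It induces an involution $w$ of $H^0(M_{\bar a})$.

Choose a base point of $M_{\bar a}$. On $Y\times M_{\bar a}$ we have $L=L_0\otimes\mathcal N$, where $L_0$ comes from $Y$ and $\mathcal N$ is the universal bundle $\mathcal P\otimes\iota^*\mathcal P^{-1}$, $\mathcal P\in\on{Pic}(Y)$. The pairing $L_0\otimes\iota^*L_0\to\cO_Y$ vanishes to order two at each of the $d$ ramification points. So $\deg L_0=-d$, and $\lambda$ has degree $2g-2+d=2h$ on $Y$. Since $\mathcal N\otimes\iota^*\mathcal N$ is trivial, $c_1(\mathcal N)$ lies in $H^1(Y)\otimes H^1(M_{\bar a})$.

It follows that $H=w\otimes(2h+\partial)$, where $\partial$ is the derivation of the exterior algebra obtained by pulling back along the Abel--Jacobi map and pairing with $-c_1(\mathcal N)$. The Abel--Jacobi map and the Poincar\'e class are inverse to each other on $H^1$ up to sign, and $1-\iota$ acts by $2$ on $H^1(Y)^-$. So $\partial$ acts on $\wedge^j$ by $\pm2j$, with a sign independent of $j$. Transposing the correspondence changes $\lambda$ to $-\lambda$. Hence $H$ is skew-adjoint for Poincar\'e duality, which forces
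\[
H=(2h-2j)\,w\quad\text{on }H^j(M_{\bar a}).
\]

By \eqref{generic} and duality, $(-1)^j\tr(\Fr,\wedge^{2h-j}H^1(Y_{\bar k})^-)=q^hc_j(a)$. For even $r$, \eqref{prym} now gives
\[
\tr(H^r\Fr_a,\cK_{\bar a})=\tr(\Fr,H^0(M_{\bar a}))\;q^h\sum_j(2h-2j)^rc_j(a).
\]
Taking $r=0$ and comparing with \eqref{mass}, we find that the first factor on the right is $2$. This proves the proposition, and with it Theorem~\ref{main}.\qed

\begin{remark}
We do not treat singular Fourier coefficients. We also do not treat $n<m-2$, or $n=m-2$ with $Y_a$ geometrically reducible. In these last two cases the orthogonal complement of $\cE$ becomes isotropic over $\bar k(X)$, and the proof that $\pi$ is proper breaks down.
\end{remark}

\end{document}
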